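# The Birkhoff conjecture for analytic billiards in dimension three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d\ge3$. We prove that if the billiard in a real-analytic, positively curved convex body in $\mathbb R^d$ is Liouville integrable near the boundary, with $C^\infty$ integrals that are independent at one glancing ray, then the body is an ellipsoid. We assume no symmetry, no closeness to an ellipsoid, and no nondegeneracy of frequencies. For analytic integrals the result is local: one nonconstant integral, defined near one glancing ray and constant on glancing rays, forces the boundary to be a quadric. We deduce the polynomial Birkhoff conjecture for smooth tables in all dimensions $d\ge3$.

## 1. Introduction

The billiard inside an ellipsoid in $\mathbb R^d$ is completely integrable [MV]. Dragović and Radnović [DR] describe its resonant trajectories in detail. Birkhoff's problem asks whether any other convex table is integrable.

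### Previous results

In the plane, rigidity is known for a foliation of the whole phase cylinder [Bi], near ellipses [ADK, KS, K], and under central symmetry [BM2]. Bolotin's version for polynomial integrals [Bo] was settled by Bialy–Mironov [BM1] and Glutsyuk [G1]. Two recent preprints [OA] prove the near-boundary conjecture for smooth planar tables.

For $d\ge3$, the known characterizations of quadrics assume a particular geometric structure: a caustic hypersurface (Berger [Be], Gruber [Gr]), a commuting billiard (Glutsyuk [G2]), or a linear integral of Joachimsthal type (Arnold–Tabachnikov [AT]). Separatrix splitting is known for certain perturbations of ellipsoids [DFR]. On the other hand, there are integrable billiards in non-quadratic cones [MY]. To my knowledge, rigidity under Liouville integrability was not known for any $d\ge3$, even for polynomial integrals or for general tables close to an ellipsoid.

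### New results

Let $M$ be $\mathbb R^d$, $\mathbb S^d$ or $\mathbb H^d$, and put $n=d-1\ge2$. For a hypersurface $S\subset M$, the billiard phase space and its boundary, the *glancing set*, are
$$P=\{(x,p)\in T^*S:|p|\le1\},\qquad \Sigma=\{|p|=1\}.$$
A *first integral* is a function invariant under the billiard map $T$. Smoothness and analyticity on $P$ are understood up to the boundary. A *quadric* in $\mathbb S^d$ or $\mathbb H^d$ is the intersection of the standard model with a quadratic cone.

**Theorem A.** *Let $S\subset M$ be a closed connected real-analytic hypersurface with positive definite second fundamental form. Suppose that on a neighbourhood of $\Sigma$ in $P$ there are $n$ Poisson commuting $C^\infty$ first integrals whose differentials are independent at some point of $\Sigma$. Then $S$ is a quadric. In $\mathbb R^d$ it is an ellipsoid.*

For an ellipsoid with distinct axes, the symmetric functions of the caustic parameters satisfy this hypothesis.

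**Theorem B.** *Let $S\subset M$ be a connected real-analytic hypersurface, not necessarily closed, with nondegenerate second fundamental form. Let $z_0\in\Sigma$ be a direction of positive normal curvature. Suppose that near $z_0$ there exists either*

1. *a nonconstant analytic first integral that is constant on $\Sigma$, or*
2. *a set of $n$ functionally independent, commuting analytic first integrals.*

*Then $S$ lies in a quadric.*

Melrose's normal form [Me] provides such local integrals in the $C^\infty$ category for every $S$. Oshima [Os] showed by example that the normal form can fail analytically. By Theorem B, it fails for every such hypersurface other than a quadric.

**Theorem C.** *Let $S\subset\mathbb R^d$ be a connected $C^\infty$ hypersurface with positive definite second fundamental form. Suppose that $n$ functionally independent, commuting analytic functions on the space of oriented lines are invariant under reflection in $S$. Then $S$ lies in a quadric.*

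An integral of free motion that is polynomial in the velocity is also polynomial in the position. So Theorem C shows that **a smooth positively curved convex body in $\mathbb R^d$, $d\ge3$, whose billiard is completely integrable by integrals polynomial in the velocity, is an ellipsoid.**

We do not treat merely continuous foliations, or the case in which both the table and the integrals are only $C^\infty$.

### Method

Along $\Sigma$ the map $T$ has a formal logarithm, the vector field of the interpolating Hamiltonian [Me, MM]. Its coefficients grow at most like $C^jj!$. We show that integrability improves this to $o(1)^jj!$. The improvement propagates to complex directions.

When $d\ge3$, there are complex directions of zero normal curvature over each real point of $S$. They can therefore be reached without continuing $S$ far into the complex domain. Unless $S$ is a quadric, a blow-up at such a direction gives a universal cubic billiard, whose logarithm does grow factorially.

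Inflection points also drive [BM1, G1], the final use of the cubic form follows Berger [Be], and Section 6 rests on Poincaré's resonance obstruction. No planar rigidity theorem is used. We use the following classical result.

**Maschke–Pick–Berwald theorem** (see [NS]). *Let $S\subset\mathbb R^d$, $d\ge3$, be a connected smooth hypersurface with nondegenerate second fundamental form $\mathrm{II}$. If $\mathrm{II}(\xi,\xi)$ divides $(\nabla\mathrm{II})(\xi,\xi,\xi)$ at every point, then $S$ lies in a quadric.*

## 2. Formal logarithms

Consider a holomorphic map defined near a complex hypersurface $\{\varepsilon=0\}$, of the form
$$T(z,\varepsilon)=(z+O(\varepsilon),\ \varepsilon+O(\varepsilon^2)).$$
Put $Ug=g\circ T$. The operator $U-1$ raises the order in $\varepsilon$, so
$$D=\log U=-\sum_{l\ge1}\frac{(1-U)^l}{l}\tag{1}$$
is a formal vector field. It preserves every tensor that $T$ preserves, because the coefficients of $e^{tD}$ are polynomials in $t$.

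Call a series $\sum g_j(z)\varepsilon^j$ **subfactorial** at a point if, on some complex neighbourhood $B$ of that point,
$$\Big(\sup_B|g_j|/j!\Big)^{1/j}\longrightarrow0.\tag{2}$$
Call $D$ subfactorial if its components are. By Cauchy's estimates, this property survives differentiation, multiplication by holomorphic functions, and holomorphic coordinate changes preserving the hypersurface.

**Lemma 1.** (a) *Locally, the coefficients of $D$ are bounded by $C^jj!$.*

(b) *Suppose the coefficients of a series satisfy such local bounds on a connected complex manifold. If (2) holds for one real ball $B\subset\mathbb R^m\subset\mathbb C^m$ in one chart, then the series is subfactorial everywhere.*

*Proof.* (a) The iterates $T^l$, $l\le j$, are defined and bounded for $z$ in a fixed ball and $|\varepsilon|\le c/j$. Only the terms $l\le j$ of (1) contribute to the coefficient of $\varepsilon^j$. Cauchy's estimate bounds that coefficient by $C2^j(j/c)^j$.

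(b) Let $K$ be compact. The two-constants theorem, applied along chains of balls, gives a compact set $K'$ and $\alpha>0$ such that
$$\sup_K|g|\le(\sup_B|g|)^\alpha(\sup_{K'}|g|)^{1-\alpha}$$
for all holomorphic $g$. Apply this to $g_j/j!$. ∎

## 3. The billiard map near glancing

Let $S$ be analytic and let $q$ be the signed distance to $S$, positive on the side of the billiard. In Fermi coordinates write a unit covector as $\varepsilon\,dq+p$. Let $z=(x,\xi)\in\Sigma$ consist of the foot point and of $p$ normalized in the metric of $S$. We identify vectors and covectors on $S$. Let $X$ be the geodesic vector field of $S$ on $\Sigma$, and put
$$k(z)=\mathrm{II}(\xi,\xi),\qquad\text{so that}\qquad Xk=(\nabla\mathrm{II})(\xi,\xi,\xi).$$
Hamilton's equations for $\frac12(\varepsilon^2+|p|_q^2)$ take the form
$$\dot q=\varepsilon,\qquad \dot\varepsilon=-k(z)+O(q,\varepsilon^2),\qquad \dot z=X(z)+O(q,\varepsilon^2).\tag{3}$$
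Here $O(q,\varepsilon^2)$ denotes an analytic term in the ideal generated by $q$ and $\varepsilon^2$.

Start at $q=0$ with $k\ne0$. The equation $q(t)/t=0$ has a unique small root $\ell$, analytic in $(z,\varepsilon)$. Flowing for time $\ell$ defines an involution $\iota$ that exchanges the two sides of $\Sigma$. Let $T$ be $\iota$ followed by $\varepsilon\mapsto-\varepsilon$. For $\varepsilon\ge0$ this is the billiard map, with $|p|^2=1-\varepsilon^2$. It preserves the pullback $\sigma$ of the symplectic form of $P$.

Since $\ddot q=-k-tXk+O(\varepsilon^2)$, the values of $\varepsilon$ at consecutive impacts are
$$\varepsilon=\tfrac12k\ell+\tfrac16(Xk)\ell^2+O(\ell^3),\qquad \varepsilon'=\tfrac12k\ell+\tfrac13(Xk)\ell^2+O(\ell^3).$$
Where $k>0$, use Lazutkin's variable $h=\varepsilon k^{-1/3}$. Then
$$T(z,h)=\big(z+hV(z)+O(h^2),\ h+O(h^3)\big),\qquad V=2k^{-2/3}X.\tag{4}$$
The function $u=h^2=k^{-2/3}(1-|p|^2)$ defines $\Sigma$ in $P$. We fix the sign of Hamiltonian vector fields so that $X_u=V$ on $\Sigma$.

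A smooth first integral $f$ on $P$ is an even function of $h$. It is $\iota$-invariant, hence $T$-invariant for both signs of $h$. By (4), $Vf=0$ on $\Sigma$. So for commuting integrals $f_1,\dots,f_n$, the vectors $X_{f_1},\dots,X_{f_n},X_u$ span an isotropic subspace at each point of $\Sigma$. Hence
$$\operatorname{rank}\ (f_1,\dots,f_n)|_\Sigma\le n-1.\tag{5}$$

## 4. A subfactorial logarithm forces a quadric

**Proposition 2.** *Let $S$ be connected and analytic, with nondegenerate second fundamental form. If $D$ is subfactorial at one point of $\Sigma$ where $k\ne0$, then $S$ lies in a quadric.*

We need two lemmas in one variable. The first is a case of Écalle's theory [E]; we include a proof.

**Lemma 3.** *Let $G(w)=w+1+O(1/w)$ be a holomorphic germ at infinity. Suppose that $v\circ G=G'v$ has a subfactorial formal solution $v=1+\sum_{j\ge1}c_jw^{-j}$. Then $G$ preserves a form $A(w)\,dw$, with $A$ holomorphic at infinity and $A(\infty)=1$.*

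*Proof.* Let $\Pi_\pm=\{\pm\operatorname{Re}w+|\operatorname{Im}w|>R\}$ with $R$ large. On $\Pi_\pm$ we have $|G^{\pm l}(w)|\ge c(|w|+l)$. The limits $A_\pm=\lim_l(G^{\pm l})'$ are the derivatives of the Fatou coordinates. They satisfy $(A_\pm\circ G)G'=A_\pm$ and tend to $1$ at infinity.

Fix $L$, and let $v_r$ be the sum of the terms of $v$ with $j\le Lr$. Subfactoriality gives $|c_j|\le C(j/16L)^j$. So $v_r$ is bounded on $|w|\ge r/8$, uniformly in $r$. The defect $v_r\circ G-G'v_r$ is bounded on $|w|\ge r/4$ and vanishes at infinity to order at least $Lr$. By Schwarz's lemma it is $O(4^{-Lr})$ on $|w|=r$. Changing $r$ by at most $2$ changes $v_r$ near this circle by $O(4^{-Lr})$.

Thus $\tilde v(w)=v_{|w|}(w)$ tends to $1$ and satisfies
$$(\tilde vA_\pm)\circ G-\tilde vA_\pm=O(4^{-L|w|}).$$
Summing along forward or backward orbits gives $\tilde vA_\pm=1+O(4^{-cL|w|})$. Since $L$ is arbitrary, $A_+/A_--1$ decays faster than every exponential in both components of $\Pi_+\cap\Pi_-$. It is a $1$-periodic holomorphic function of a Fatou coordinate, so it vanishes. Hence $A_+$ and $A_-$ glue. ∎

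**Lemma 4.** *The formal logarithm at $s=1$ of*
$$G(s)=\frac{2}{\sqrt{18-(2s+1)^2}-1}=s+\tfrac53(s-1)^2+\cdots$$
*is not subfactorial.*

*Proof.* Suppose it is. Lemma 3, in the variable $w=3/(5(1-s))$, gives a $G$-invariant meromorphic form $\alpha$ near $1$ with a double pole.

For $|s|\le1$ we have $\operatorname{Re}(18-(2s+1)^2)\ge9$, with equality only at $s=1$. So $G$ is holomorphic near the closed unit disc, and maps every point of it except $1$ into the open disc. Real points just below $1$ are attracted to $1$. By Vitali's theorem, so is the whole disc.

Pulling back by iterates of $G$ therefore extends $\alpha$ to a neighbourhood of the closed disc, with no further poles. Since $G'(-1/2)=0$, the extension vanishes at $-1/2$.

We have $G=I\circ J$, where $I(s)=1/s$ and $J$ is the local involution defined by $J^2+J+s^2+s=4$. Thus $IGI=G^{-1}$, and $I^*\alpha$ is also invariant near $1$. The ratio $I^*\alpha/\alpha$ is an invariant holomorphic germ. It is constant, since it is constant along an orbit converging to $1$.

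This symmetry extends $\alpha$ to the Riemann sphere. There it has one double pole, no other pole, and a zero. This is impossible, because its divisor has degree $-2$. ∎

*Proof of Proposition 2.* Complexify a small ball in $S$ around the given base point. Over it, consider the bundle $\Sigma_{\mathbb C}$ of all complex vectors with $\langle\xi,\xi\rangle=1$. Its fibres are connected, because $n\ge2$. The system (3) is holomorphic near all of $\Sigma_{\mathbb C}$. So $T$ is holomorphic near the connected set $\Sigma_{\mathbb C}\setminus\{k=0\}$. By Lemma 1, $D$ is subfactorial at every point of this set.

Suppose that $k=0$ and $Xk\ne0$ at some point of $\Sigma_{\mathbb C}$. Choose coordinates $z=(t,y)$ centred there, with $X=\partial_t$ and $k=t\kappa(t,y)$, where $\kappa_0=\kappa(0,0)\ne0$. Substitute
$$t=\lambda\tau,\qquad \varepsilon=\lambda^2E,\qquad q=\lambda^3Q,$$
and divide time by $\lambda$. Then (3) becomes
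$$Q'=E,\qquad E'=-\tau\kappa(\lambda\tau,y)+O(\lambda^2),\qquad \tau'=1+O(\lambda^3),\qquad y'=O(\lambda^4).$$

This system is holomorphic at $\lambda=0$. As in Section 3, it defines a holomorphic billiard map in $(\lambda,\tau,y,E)$ near $(0,1,0,0)$, which preserves $\lambda$ and has the form considered in Section 2. For $\lambda\ne0$ this map is conjugate to $\mathrm{id}\times T$, so its logarithm is subfactorial there. By Lemma 1 its logarithm is also subfactorial at $\lambda=0$.

Restrict to the invariant surface $\lambda=0$, $y=0$, where $Q''=-\kappa_0\tau$. Between impacts at $\tau_0$ and $\tau_1$,
$$Q=-\tfrac{\kappa_0}6(\tau-\tau_0)(\tau-\tau_1)(\tau+\tau_0+\tau_1).$$
The reflection law at $\tau_1$ is therefore
$$(\tau_0-\tau_1)(\tau_0+2\tau_1)+(\tau_2-\tau_1)(\tau_2+2\tau_1)=0.$$
Put $s=\tau_0/\tau_1$. Then $s-1$ is a defining function of $\{E=0\}$, and the reflection law says that $\tau_1/\tau_2=G(s)$. Hence the logarithm of $G$ is subfactorial, contradicting Lemma 4.

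We conclude that, at each real point $x$ of the ball, the cubic form $Xk$ vanishes on the complex cone $\{k=0\}$ away from $\{\langle\xi,\xi\rangle=0\}$. If $x$ is not umbilic, these two cones have no common component. For $n\ge3$ this holds because the metric is irreducible. For $n=2$ it holds because the two factors of the metric are complex conjugate and $k$ is real. As $k$ is square-free, $k$ divides $Xk$. On an open set of umbilics the divisibility is immediate. By continuity it holds on the whole ball.

In $\mathbb R^d$, apply the Maschke–Pick–Berwald theorem. In general, the divisibility says that along every complex geodesic through a real point of $S$, a zero of $q$ of order at least three at that point has order at least four. This condition is independent of the defining function and of the parametrization. So the same theorem applies in a Beltrami–Klein chart, where geodesics are straight lines. Analyticity extends the conclusion to all of $S$. ∎

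## 5. Analytic and polynomial integrals

*Proof of Theorem B.* In case 2, move $z_0$ to a nearby point of $\Sigma$ where the rank in (5) is maximal. There is an analytic submersion $F$ with $F(f_1,\dots,f_n)=0$ on $\Sigma$ near that point. By independence, this integral is not identically zero. So it suffices to treat case 1.

Subtract a constant, move $z_0$, and change sign if necessary. The integral is then $u^m$ times a positive analytic function. Its $m$-th root $\rho$ is an analytic integral vanishing simply on $\Sigma$. Thus $r=h\sqrt{\rho/u}$ is a $T$-invariant analytic coordinate.

The field $X_\rho$ preserves $r$, commutes with $T$, and is a nonzero multiple of $V$ on $\Sigma$. Choose analytic coordinates $(t,y,r)$ with $X_\rho=\partial_t$. By (4),
$$T(t,y,r)=\big(t+rA(y,r),\ y+r^2B(y,r),\ r\big).$$
The iterates $T^l$, $l\le j$, are now defined for $|r|\le c/\sqrt j$, and their components are $O(\sqrt j)$. The proof of Lemma 1(a) bounds the $j$-th coefficient of $D$ by $(C\sqrt j)^j$. So $D$ is subfactorial, and Proposition 2 applies. ∎

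*Proof of Theorem C.* We show that every open piece of $S$ contains an analytic open piece. Write the piece as $x_d=\phi(x')$. For $x\in\mathbb R^d$, $e\in\mathbb S^{n-1}$ and $w\in\mathbb R$, evaluate $f=(f_1,\dots,f_n)$ on the line through $x$ with direction $(e,w)$. Let $J(x,e,w)$ be the Jacobian determinant with respect to $(e,w)$.

The analytic function $J$ is not identically zero. Indeed, at a regular line, $\ker df$ is Lagrangian. In suitable Darboux coordinates $(a,b)$, the pencils through the points of that line have tangent spaces $\{da+t\,db=0\}$. A real Lagrangian subspace is transverse to this space for $t=i$, and hence for all but finitely many real $t$.

Reflection invariance gives $J=0$ when $x\in S$ and $w=\nabla\phi(x')\cdot e$. There are two cases.

- Suppose $J$ vanishes for all $x$ in the piece and all $(e,w)$. Fix $(e,w)$ with $J(\cdot,e,w)\not\equiv0$. Take the least $l$ for which $\partial_{x_d}^lJ$ does not vanish identically on the piece. The implicit function theorem for $\partial_{x_d}^{l-1}J$ shows that $\phi$ is analytic on some open set.
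- Otherwise, apply the same argument to the $w$-derivatives of $J$ along $w=\nabla\phi\cdot e$. On an open set we obtain $\nabla\phi\cdot e=A(x',\phi,e)$ with $A$ analytic. Taking $n$ independent vectors $e$ gives an analytic system $\nabla\phi=B(x',\phi)$. Integration along rays shows that $\phi$ is analytic there.

Over an analytic piece, the $f_i$ are analytic in $(z,\varepsilon)$ and even in $\varepsilon$. So they are analytic on $P$, and Theorem B applies. Thus $k$ divides $Xk$ on a dense subset of $S$, and hence everywhere. The Maschke–Pick–Berwald theorem finishes the proof. ∎

## 6. Smooth integrals: proof of Theorem A

By Proposition 2, it suffices to show that $D$ is subfactorial somewhere. Assuming the contrary, we rescale the coefficients of $D$ where they are largest. The limits satisfy two families of linear relations, which together force them to vanish.

### Step 1. Invariant tori

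Near the point of independence, the rank in (5) equals $n-1$. After renumbering, $y=(f_1,\dots,f_{n-1})$ is a submersion on $\Sigma$ there. By Sard's theorem, choose a nearby point $z_1\in\Sigma$ such that $y(z_1)$ is a regular value of $y|_\Sigma$. Let $\Lambda$ be the component through $z_1$ of this compact fibre. Near $\Lambda$ the fibres of $y|_\Sigma$ are compact and connected, so (5) gives $f_n=F(y)$ on $\Sigma$.

The integral $\rho=f_n-F(y)$ has the form $b(z)u+O(u^2)$, with $b(z_1)\ne0$. By (4), $Vb=0$. The flows of the $X_{y_i}$ preserve $\rho$ and $\Sigma$, and hence the set $\{b\ne0\}$. Together with $V$, these fields span $T\Lambda$. So $b\ne0$ on $\Lambda$, and we may assume $b>0$.

The Liouville–Arnold construction for $(y,\rho)$ now gives smooth angles $\theta\in\mathbb R^n/2\pi\mathbb Z^n$. It applies up to the boundary, because the commuting flows are tangent to $\Sigma$. Put $r=h\sqrt{\rho/u}$. The map $T$ commutes with these flows, so it is a translation on each torus.

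By (4), this translation is $rb^{-3/2}X_\rho\theta+O(r^2)$. Therefore $b$ depends only on $y$, and we replace $\rho$ by $\rho/b(y)$. We obtain $C^\infty$ coordinates $(\theta,y,r)$ with
$$z=\gamma(\theta,y)+O(r^2),\qquad h=r+O(r^3),\qquad V=\omega(y)\cdot\partial_\theta,\tag{6}$$
$$T(\theta,y,r)=(\theta+\Omega(y,r),y,r),\qquad \Omega=r\omega(y)+O(r^2).\tag{7}$$
Here $O(r^m)$ means $r^m$ times a smooth function. After translating and rescaling $y$, the coordinates cover a neighbourhood of $K=\{|y|\le3\}\subset\Sigma$.

### Step 2. The interpolating Hamiltonian

Since $D$ preserves $\sigma$, the formal $1$-form $\sigma(D,\cdot)$ is closed. It vanishes on $\Sigma$. Integrating in $h$ and using (4), we get $D=X_H$ with
$$H=\sum_{j\ge1}\frac{2}{j+2}\,a_j(z)h^{j+2},\qquad a_1=1,\qquad H\circ T=H.$$
By Lemma 1(a), $|a_j|\le C_0^jj!$ on a fixed complex neighbourhood of $K$.

The Hamiltonian field of the $j$-th term is
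$$Y_j=h^ja_jX_u+\tfrac2{j+2}h^{j+2}X_{a_j}.$$
The fields $X_u$ and $X_{a_j}$ are holomorphic in $(z,u)$. So, in a fixed finite analytic atlas,
$$Y_jz=h^ja_jV+O\Big(|h|^{j+2}\big(|a_j|+\tfrac1j|\nabla a_j|\big)\Big),\qquad Y_j\log h=O\big(\tfrac1j|h|^j|\nabla a_j|\big).\tag{8}$$

If $H$ is subfactorial at a point, so is $D$. By our assumption and Lemma 1(b), we therefore have
$$c=\limsup_j\Big(\max_{|y|\le1}|a_j|/j!\Big)^{1/j}>0 .$$

### Step 3. Majorants

Take a smooth positive function of $y$ that equals $1$ for $|y|\le1$ and is at most $c/(2C_0)$ for $|y|\ge2$. Let $R(y)$ be the constant multiple of it for which
$$P_j=\max_K\frac{|a_j|R^j}{j!}\qquad\text{satisfies}\qquad\limsup_jP_j^{1/j}=1.01.$$
The constant is at most $1.01/c$. Hence $|a_j|R^j/j!<1$ where $|y|\ge2$. Put
$$P_j^*=\max(1,P_1,\dots,P_j)\le C(1.02)^j,\qquad M_j=P_j^*\,j!\,R^{-j}.$$

For real $z$ with $|y|\le5/2$ and small real $v$, we claim that
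$$|a_j(z+iv)|\le M_j(z)\,e^{Cj|v|}.\tag{9}$$
Indeed, the subharmonic function
$$\tau\mapsto j^{-1}\log\big(|a_j(z+\tau v/|v|)|/M_j(z)\big)$$
is uniformly bounded above on a fixed disc. On the real diameter it is at most $b\tau+C\tau^2$, with $b$ real and bounded, by Taylor's formula for $\log R$. Subtract the real part of this polynomial. The result is bounded above on the upper half-disc and is nonpositive on the diameter. By harmonic measure, it is at most $C|v|$ at $\tau=i|v|$. This proves (9).

### Step 4. The effect of one coefficient

Let $z_0$ be real with $|y(z_0)|\le2$. In this step $R$ and $M_l$ are evaluated at $z_0$, and all constants are uniform in $z_0$ and $j$. Fix a large $L$, and for large $j$ consider
$$\mathcal U=\{|z-z_0|\le L/j,\ |h|\le2.5R/j\}.$$
By (9) and Cauchy's estimates, $|\partial^\alpha a_l|\le Cl^{|\alpha|}M_l$ on $\mathcal U$, for $l\le j$ and $|\alpha|\le2$. Since $2.5\cdot1.02=2.55<e$,
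$$\sum_{l=2}^j lM_l|h|^{l-2}\le C\sum_{l\ge2}l\cdot l!\,(2.55/l)^{l-2}<\infty .$$
Hence on $\mathcal U$ the field $W_j=Y_1+\dots+Y_j$ satisfies
$$W_jz=hV+O(h^2),\qquad W_j\log h=O(h^2).$$
Its Lipschitz constant in the coordinates $(z,\log h)$ is $O(1/j)$. The same holds for $W_{j-1}$.

Let $\varphi_j$ be the time-one map of $W_j$. There is $j_0$ such that, for $j>j_0$ and $|h|\le2R/j$, the trajectories of $W_j$ and $W_{j-1}$ from $(z_0,h)$ stay in $\mathcal U$ for $0\le t\le1$. Both have the form
$$\big(z_0+thV(z_0)+O(j^{-2}),\ h(1+O(j^{-2}))\big).$$
By (8) and Gronwall's inequality, they differ by $O(M_j|h|^j)$ in the coordinates $(z,\log h)$. Integrating the difference of their equations gives, at $(z_0,h)$,
$$\Phi_j:=\frac{z\circ\varphi_j-z\circ\varphi_{j-1}}{h^j}=V(z_0)\int_0^1a_j\big(z_0+thV(z_0)\big)\,dt+O(M_j/j).\tag{10}$$
Similarly, for $|z-z_0|\le1/j$ and $|h|\le2R/j$, formula (4) gives
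$$\Psi_j:=\frac{(U-1)(h^{j+2}a_j)}{h^{j+2}}=a_j\big(z+hV(z)\big)-a_j(z)+O(M_j/j).\tag{11}$$
Both $\Phi_j$ and $\Psi_j$ are holomorphic in $h$ and are $O(M_j)$ on these discs.

### Step 5. Rescaling

The sequence $P_j$ is unbounded, so $P_N=P_N^*>1$ for infinitely many $N$. For such $N$, let the maximum defining $P_N$ be attained at $z_N=\gamma(\theta_N,y_N)$. Then $|y_N|<2$. Pass to a subsequence along which $z_N$ converges, and put $\omega=\lim\omega(y_N)$.

From now on $R$ and $M_j$ are evaluated on the torus $\Lambda_N=\{y=y_N\}$. Set
$$\delta=R/N,\qquad \eta=M_N\delta^N=P_NN!/N^N\ge e^{-N}.$$
For $j=N-m\ge1$,
$$M_j\delta^j/\eta\le j!\,N^m/N!\le(N/j)^m.\tag{12}$$

In a chart around $\lim z_N$, consider the functions
$$x\mapsto\eta^{-1}\delta^{N-m}a_{N-m}\big(z_N+\delta\,\partial_\theta\gamma(\theta_N,y_N)x\big),\qquad x\in\mathbb C^n.$$
By (9), (12) and Montel's theorem, along a diagonal subsequence they converge locally uniformly to entire functions $\beta_m$, $m\ge0$. Since $R$ is constant on $\Lambda_N$, it changes only by $O(\delta^2)$ along these tangent displacements. Hence
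$$|\beta_m(x)|\le e^{C|\operatorname{Im}x|}\quad\text{for all }m,\qquad|\beta_0(0)|=1.\tag{13}$$

Write $\partial=\omega\cdot\nabla_x$ and $h=\delta s$. For $j=N-m>j_0$, consider the coefficients of $s^l$ in $\eta^{-1}\delta^j\Phi_j$ and in $\eta^{-1}\delta^j\Psi_j$, with $z_0\in\Lambda_N$. By (12) and Cauchy's estimate on $|s|\le2N/j$, they are bounded by
$$C\,2^{-l}(j/N)^{l-m}.\tag{14}$$
Take $z=z_0=\gamma(\theta_N+\delta x,y_N)$, with $x\in\mathbb R^n$ and $m$ fixed. By (10) and (11), these coefficients converge respectively to
$$V(\lim z_N)\,\frac{\partial^l\beta_m(x)}{(l+1)!}\quad(l\ge0),\qquad\qquad\frac{\partial^l\beta_m(x)}{l!}\quad(l\ge1).\tag{15}$$

### Step 6. The first family of relations

The field $D-W_N$ raises the order in $h$ by at least $N+1$. Hence, as Taylor series in $h$,
$$z\circ T-z\circ\varphi_{j_0}=\sum_{j=j_0+1}^Nh^j\Phi_j+O(h^{N+1}).$$
Fix $p\ge0$, take the coefficient of $h^{N-p}$, and multiply it by $\delta^{N-p}/\eta$.

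The left side is holomorphic on a fixed disc, so it contributes $O(e^N(C\delta)^{N-p})$, which tends to $0$. On the right, (14) bounds the term $j=N-m$, $m\ge p$, by
$$C2^{p-m}(N/j)^p\le C2^{p-m}(m+1)^p.$$
Since $V\ne0$, dominated convergence and (15) give
$$\sum_{l\ge0}\frac{\partial^l\beta_{p+l}}{(l+1)!}=0\quad\text{on }\mathbb R^n,\qquad p=0,1,2,\dots\tag{16}$$

### Step 7. The resonance relations

Let $H_N$ be the sum of the first $N$ terms of $H$, and put
$$E_N(z,s)=\frac{N\,(H_N\circ T-H_N)(z,\delta s)}{2\eta\,\delta^2s^{N+2}}=\sum_{j=1}^N\frac N{j+2}\,s^{j-N}\eta^{-1}\delta^j\Psi_j(z,\delta s).$$
Since $H\circ T=H$ and $U-1$ raises the order, $E_N=O(s^2)$.

Let $z$ be a complex point within distance $1/N$ of $\Lambda_N$, and let $p\ge2$. By (14), the term $j=N-m>j_0$ contributes at most $C2^{-p-m}$ to the coefficient of $s^p$. The terms $j\le j_0$ contribute $O(Ne^N(C\delta)^{N+p})$, because those $\Psi_j$ are holomorphic on a fixed disc. So $E_N$ is uniformly bounded for such $z$ and $|s|\le7/4$. By (15),
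$$E_N\big(\gamma(\theta_N+\delta x,y_N),s\big)\longrightarrow E(x,s)=\sum_{m\ge0}\sum_{p\ge2}\frac{s^p\,\partial^{p+m}\beta_m(x)}{(p+m)!}.$$

Now evaluate on the exact invariant tori. At the point $(\theta,y,r)=(\theta_N+\delta x,y_N,\delta s)$, with $x$ and $s$ real, put
$$g_N(x,s)=\frac{N\,(H_N\circ T-H_N)}{2\eta\,\delta^2s^{N+2}}=(h/r)^{N+2}E_N(z,h/\delta).$$
By (6), the quantities $N(z-\gamma)$ and $N(h/r-1)$ are $O(1/N)$, together with all their $s$-derivatives. Therefore $g_N\to E$ pointwise. Moreover, $g_N$ and each of its $s$-derivatives are bounded on $\mathbb R^n\times[-\frac32,\frac32]$, uniformly in $N$.

For fixed $s\ne0$, the function $g_N$ is periodic in $x$. By (7), it is a coboundary for translation by $\Omega(y_N,\delta s)/\delta$. So its Fourier coefficient at a frequency $\zeta\in\delta\mathbb Z^n$ vanishes whenever
$$\zeta\cdot\Omega(y_N,\delta s)/\delta=2\pi\mu,\qquad\mu\in\mathbb Z.\tag{17}$$

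We pass this vanishing to the limit. For bounded $\beta$ and $\chi\in C_c^\infty(\mathbb R^n)$, write
$$\langle\beta,\chi\rangle=\int\beta\,\check\chi\,dx,\qquad\check\chi(x)=(2\pi)^{-n}\int\chi(\zeta)e^{-i\zeta\cdot x}d\zeta .$$
Put $\nu=\zeta\cdot\omega$. Then $\langle e^{i\zeta\cdot x},\chi\rangle=\chi(\zeta)$ and $\langle\partial\beta,\chi\rangle=\langle\beta,i\nu\chi\rangle$.

Fix $\zeta_0\in\mathbb R^n$, and let $\chi$ be supported in a small neighbourhood of $\zeta_0$. Let
$$\mathcal M=\{\mu\in\mathbb Z:0<2\pi|\mu|\le|\zeta_0\cdot\omega|\},$$
which may be empty. For $\mu\in\mathcal M$ put $s_\mu(\zeta)=2\pi\mu/\nu$. By (7), for large $N$ equation (17) has a solution $s_{\mu,N}(\zeta)\in(-\frac54,\frac54)$ near $\zeta_0$, and $s_{\mu,N}\to s_\mu$ in $C^\infty$.

Take a smooth cutoff $\vartheta$ supported in $(-\frac32,\frac32)$ and equal to $1$ on $[-\frac54,\frac54]$. Write $\vartheta(s)g(x,s)=\int g^\tau(x)e^{i\tau s}d\tau$, and define
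$$\mathcal A_N(g)=\int\big\langle g^\tau,\chi e^{i\tau s_{\mu,N}}\big\rangle\,d\tau .$$
This functional sends $e^{i\zeta\cdot x}G(s)$ to $\chi(\zeta)G(s_{\mu,N}(\zeta))$. Expanding the smooth function $g_N$ in its Fourier series, we get $\mathcal A_N(g_N)=0$.

Integration by parts gives, uniformly in $N$,
$$|g_N^\tau(x)|\le\frac{C}{(1+|\tau|)^{n+3}},\qquad\big|(\chi e^{i\tau s_{\mu,N}})^\vee(x)\big|\le C\,\frac{(1+|\tau|)^{n+1}}{(1+|x|)^{n+1}}.$$
By dominated convergence, the limiting functional annihilates $E$. By (13) and Cauchy's estimates, the series for $E$ converges uniformly with all its $s$-derivatives. Evaluating it term by term gives
$$\sum_{m\ge0}\Big\langle\beta_m,\ \chi\sum_{p\ge2}\frac{s_\mu^p(i\nu)^{p+m}}{(p+m)!}\Big\rangle=0,\qquad\mu\in\mathcal M.\tag{18}$$

### Step 8. The contradiction

Consider smooth functions $F(\zeta,w)=\sum_mF_m(\zeta)w^m$ that are supported near $\zeta_0$ in $\zeta$ and holomorphic in $w$ on a disc of radius greater than $1$. By (13), the sum
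$$\mathcal L(F)=\sum_m\langle\beta_m,F_m\rangle$$
converges absolutely. Let
$$\psi(t)=\frac{e^{it}-1}{it}=\sum_{l\ge0}\frac{(it)^l}{(l+1)!}.$$
The relations (16) say that $\mathcal L\big(F\psi(\nu w)\big)=0$ for every such $F$.

Summing finite geometric series gives
$$\sum_{m\ge0}w^m\sum_{p\ge2}\frac{s^p(i\nu)^{p+m}}{(p+m)!}=i\nu s^2\,\frac{\psi(\nu w)-\psi(\nu s)}{w-s}.$$
We have $\psi(\nu s_\mu)=0$ and $\nu s_\mu^2\ne0$. Since $\chi$ is arbitrary, the relations (18) say that
$$\mathcal L\Big(\chi\,\frac{\psi(\nu w)}{w-s_\mu}\Big)=0,\qquad\mu\in\mathcal M.$$

At $\zeta=\zeta_0$, the poles of $1/\psi(\nu w)$ in the closed unit disc are exactly the points $s_\mu$, $\mu\in\mathcal M$. They are simple, with residues $s_\mu$. So for $\zeta$ near $\zeta_0$,
$$1=F(\zeta,w)\,\psi(\nu w)+\sum_{\mu\in\mathcal M}s_\mu\frac{\psi(\nu w)}{w-s_\mu},$$
where $F$ is smooth in $\zeta$ and holomorphic in $w$ on a fixed disc of radius greater than $1$. Multiply by $\chi$ and apply $\mathcal L$. We obtain
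$$\langle\beta_0,\chi\rangle=\mathcal L(\chi)=0.$$

Since $\zeta_0$ was arbitrary, the Fourier transform of the bounded function $\beta_0|_{\mathbb R^n}$ vanishes. This contradicts $|\beta_0(0)|=1$. Hence $D$ is subfactorial at some point, and Proposition 2 completes the proof of Theorem A. ∎
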